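\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[hscale=0.7,vscale=0.75,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\ee{\mathbf{e}}
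\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Minimal exponents and poles of Igusa zeta functions]
{Sums of products, minimal exponents, and poles of Igusa zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nontrivial poles of the Igusa zeta function of a polynomial are expected to have
real part at most $-\alpha$, where $\alpha$ is the minimal exponent. This is
classical for $\alpha\le 1$. For $\alpha>1$, we prove that their real part is at most
$-(\alpha+1)/2$, in any dimension, over any $p$-adic field, and for arbitrary
singularities. We then prove the expected bound $-\alpha$ for general linear
combinations of arbitrary products of polynomials vanishing at a point, and we compute
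the minimal exponent of these combinations. Both results come from an inequality between
log discrepancies and minimal exponents, which holds for a class of ideals
we call \emph{decomposable}.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ with residue field of cardinality $q$, and let
$f\in K[x_1,\dots,x_n]$ be nonconstant. The distribution of the values of $f$
near zero is encoded in the Igusa zeta functions
\[
Z_\Phi(s,\omega)=\int_{K^n}\Phi(x)\,\omega(\ac f(x))\,|f(x)|^s\,dx,
\]
where $\Phi$ is locally constant with compact support and $\omega$ is a character
of the group of units. These are rational functions of $q^{-s}$ \cite{Igu00}.
Smooth points of the hypersurface $f=0$ only contribute a denominator $1-q^{-1-s}$, and only when
$\omega$ is trivial. The poles that remain once this factor is cleared will be called
\emph{nontrivial}. They govern the decay of $p$-adic oscillatory integrals and the error
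term in the number of solutions of $f\equiv 0$ modulo high powers of $p$ (see \cite{Den91}).

There is a similar distinction among the roots of the Bernstein--Sato polynomial $b_f(s)$.
Smooth points account for a factor $s+1$, and the negative of the largest root of
$b_f(s)/(s+1)$ is the \emph{minimal exponent} $\alpha$ of $f$. In line with the strong monodromy conjecture,
one expects that
\begin{equation}
\label{eq:conj}
\re(s_0)\le -\alpha\quad\text{for every nontrivial pole $s_0$.}
\end{equation}
We refer to \cite{CMN19,CN24} for this problem and its role in Igusa's conjecture on
exponential sums. Over $\R$ or $\C$, the analogous bound comes from the functional equation
defining $b_f(s)$ and integration by parts. No such argument is available over $K$.

If $\alpha\le1$, then $\alpha$ is the log canonical threshold of $f$ and
\eqref{eq:conj} can be read off a log resolution. The problem lies in the range $\alpha>1$,
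which is that of rational singularities \cite{Sai93}. Here a resolution typically produces
candidate poles to the right of $-\alpha$, and \eqref{eq:conj} predicts that all of
them cancel.

Under nondegeneracy assumptions, both sides of \eqref{eq:conj} can be studied through the Newton
polyhedron of $f$; see, e.g., \cite{Sai88,Loe90,DH01}. For arbitrary $f$, stationary phase
bounds the nontrivial poles in terms of the log canonical threshold of the ideal
$(f)+J_f^2$, where $J_f$ is generated by the partial derivatives of $f$ (cf.\ \cite{CMN19}).
Cluckers and Musta\c t\u a \cite{CM} proved that this threshold is at most $\alpha$, and that it is larger
than one if the singularities are rational. These results do not give a bound on the poles that
improves as $\alpha$ grows.

In this paper we give such a bound. We write $\alpha_P(f)$ for the
minimal exponent at a point $P$.

\begin{introtheorem}[Theorem~\ref{t:poles}]
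\label{t:A}
Let $\alpha>1$ be a real number such that $\alpha_P(f)\ge\alpha$ for every
$P\in\Supp\Phi$ with $f(P)=0$. Then every nontrivial pole $s_0$ of $Z_\Phi(s,\omega)$ satisfies
\[
\re(s_0)\le-\frac{\alpha+1}{2}.
\]
\end{introtheorem}

This falls short of \eqref{eq:conj}, which we do not prove in general. The theorem
covers half of the distance between the classical bound $-1$ and the expected bound $-\alpha$.
It gives, for instance, a power saving in the number of solutions of $f\equiv 0$ modulo $p^m$
whose exponent only depends on $\alpha$ (see Corollary~\ref{c:count}).

We then look for polynomials for which \eqref{eq:conj} can be proved in full. A polynomial defining a
hypersurface that is singular at the origin can be written, in many ways, as a sum of
products of two polynomials vanishing there. Our second result says that \eqref{eq:conj} holds
once the terms of any such expression are rescaled by general constants.

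\begin{introtheorem}[Theorem~\ref{t:general}]
\label{t:B}
Let $g_1,h_1,\dots,g_r,h_r\in K[x_1,\dots,x_n]$ be nonzero polynomials vanishing at
a point $P\in K^n$, and let $f=\sum c_jg_jh_j$ where $(c_1,\dots,c_r)\in K^r$ is general. Then
\[
\alpha_P(f)=\lct_P(g_1h_1,\dots,g_rh_r),
\]
and for $\Phi$ supported near $P$ every nontrivial pole of $Z_\Phi(s,\omega)$ has real part at most
$-\alpha_P(f)$.
\end{introtheorem}

When the factors are monomials, $f$ is a general polynomial with given support and
the threshold is the reciprocal of the Newton distance. In Theorem~\ref{t:B}, no condition is
imposed on the singularities of the factors or on the way they intersect.

Both theorems are deduced from a statement about complex singularities. We say that an ideal is
\emph{decomposable} at $P$ if it is generated by products of two polynomials vanishing at $P$.
We denote by $A(v)$ the log discrepancy of a divisorial valuation $v$.

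\begin{introtheorem}[Theorem~\ref{t:discrepancy}]
\label{t:C}
Let $\fc\subset\C[x_1,\dots,x_n]$ be decomposable at $P$, and let $f\ne0$ be a polynomial that is
integral over $\fc$ at $P$. Then $\alpha_P(f)\le\lct_P(\fc)$. If moreover $\alpha_P(f)>1$, then
\[
A(v)\ge v(f)+(\alpha_P(f)-1)\,v(\fc)
\]
for every divisorial valuation $v$ with center $P$.
\end{introtheorem}

For monomial ideals, the first assertion amounts to the known upper bound for the minimal exponent in terms of
weighted orders \cite{CDM}. Some hypothesis on $\fc$ is necessary, as the assertion
fails for $\fc=(f)$ whenever $\alpha_P(f)>1$. The theorem applies to every singular point,
since $f$ is integral over $\fm_PJ_f$.

To prove Theorem~\ref{t:C}, we cut out a small region attached to $v$ using the factors of the generators of $\fc$.
Each factor is only required to vanish to order strictly less than $v(\fc)$. For this reason,
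cutting an oscillatory integral down to the region amounts to averaging over \emph{small}
perturbations of the phase $f$. We control these perturbations by taking high moments, a device that
goes back to Mordell's work on exponential sums \cite{Mor32}. The moments are estimated using
Saito's Thom--Sebastiani theorem \cite{Sai94} and the restriction theorem of Musta\c t\u a and
Popa \cite{MP20a}.

Sections~\ref{s:prelim}--\ref{s:decomposable} take place over $\C$. In the last two sections we fix an
embedding $K\subset\C$ and use it to define the invariants of singularities.

\section{Log discrepancies and minimal exponents}
\label{s:prelim}

Let $X=\A^n$ and let $P\in X$ be a closed point, with maximal ideal $\fm_P$.
By a \emph{divisorial valuation with center $P$} we mean a valuation $v=\ord_E$, where $E$ is a
prime divisor on a smooth variety $Y$ with a proper birational morphism $\pi\colon Y\to X$ such that
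$\pi(E)=\{P\}$. Its \emph{log discrepancy} is $A(v):=\ord_E(K_{Y/X})+1$.
The \emph{log canonical threshold} at $P$ of a nonzero ideal $\fa\subset\fm_P$ is given by
\begin{equation}
\label{eq:lct}
\lct_P(\fa)=\inf_v\frac{A(v)}{v(\fa)},
\end{equation}
where $v$ ranges over the divisorial valuations with center $P$. The infimum does not change if one also allows
divisors whose center merely contains $P$. We set $\lct_P(\fa)=\infty$ if
$\fa\not\subset\fm_P$. The function $P\mapsto\lct_P(\fa)$ is lower semicontinuous in the Zariski topology.
We refer to \cite{Kol97} for these facts.

The log discrepancy $A(v)$ is the codimension of the cylinder of arcs attached to $v$ \cite{ELM04}.
We will use the following counterpart of this cylinder in $\C^n$.

\begin{lemma}
\label{l:tube}
Let $v$ be a divisorial valuation with center $P$. There are compact sets $\Omega_t\subset\C^n$, defined for
small $t>0$, and a constant $c>0$, such that $\vol(\Omega_t)\ge c\,t^{2A(v)}$ and
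\[
\sup_{\Omega_t}|g|=O(t^{v(g)})\quad\text{as $t\to0$}
\]
for every nonzero polynomial $g$. In particular, $\Omega_t$ shrinks to $P$.
\end{lemma}

\begin{proof}
With the above notation, take coordinates $y_1,\dots,y_n$ on a small closed polydisc in $Y$, centered at a
general point of $E$, such that $E$ is defined by $y_1$. On this polydisc, $\pi$ is injective away from $E$
and its Jacobian determinant is a unit times $y_1^{A(v)-1}$. Let $\Omega_t$ be the image of the subset where $|y_1|\le t$.
The first property follows by change of variables. The second holds because
$y_1^{v(g)}$ divides $g\circ\pi$.
\end{proof}

Let now $f$ be a nonconstant polynomial with $f(P)=0$. The \emph{Bernstein--Sato polynomial} of
$f$ at $P$ is the monic polynomial $b_{f,P}(s)$ of least degree such that
\[
b_{f,P}(s)f^s=B(s)f^{s+1}
\]
for some differential operator $B(s)$, polynomial in $s$, defined in a neighborhood of $P$. Its roots are negative
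rational numbers \cite{Kas76}, and $-1$ is one of them. The \emph{minimal exponent} $\alpha_P(f)$ is the negative of the largest
root of $b_{f,P}(s)/(s+1)$. If there is no such root, which happens exactly when $P$ is not a critical point of $f$,
then $\alpha_P(f)=\infty$. A general reference is \cite[Section~6]{MP20a}.

\begin{theorem}
\label{t:facts}
Let $f$ be a nonconstant polynomial with $f(P)=0$.
\begin{enumerate}
\item
\label{i:lct}
\textup{(\cite[Theorem~10.6]{Kol97})}
We have $\lct_P(f)=\min\{\alpha_P(f),1\}$.
\item
\label{i:restriction}
\textup{(\cite[Theorem~E]{MP20a})}
If $Y\subset X$ is a smooth subvariety through $P$ on which $f$ is not identically zero, then
$\alpha_P(f|_Y)\le\alpha_P(f)$.
\item
\label{i:TS}
\textup{(\cite{Sai94})}
If $g$ is a nonconstant polynomial in another set of variables and $g(P')=0$, then
$\alpha_{(P,P')}(f+g)=\alpha_P(f)+\alpha_{P'}(g)$.
\end{enumerate}
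\end{theorem}

\begin{remark}
\label{r:nearby}
Every critical point $P'$ of $f$ that is close enough to $P$ satisfies $f(P')=0$ and
$\alpha_{P'}(f)\ge\alpha_P(f)$. Indeed, $f$ has finitely many critical values, and the functional
equation at $P$ is also valid at $P'$.
\end{remark}

\section{Oscillatory integrals in holomorphic families}

For $w\in\C$, we write $\ee(w):=\exp(w-\bar w)$. This is a unitary character of $\C$.
Integrals over $\C^N$ are taken with respect to the Lebesgue measure.
The goal of this section is the following estimate.

\begin{theorem}
\label{t:uniform}
Let $f,g_1,\dots,g_r$ be polynomials on $\C^n$, with $f$ nonconstant, and let $\varphi\in C_c^\infty(\C^n)$
be real valued. Let $0<a<a'$, and assume that every critical point $P\in\Supp\varphi$ of $f$ satisfies
$f(P)=0$ and $\alpha_P(f)>a'$. Then there are $\delta,C>0$ such that the integral
\[
I(\lambda,y):=\int_{\C^n}\varphi\;\ee\Big(\lambda\big(f+\textstyle\sum_j y_jg_j\big)\Big)
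\]
satisfies $|I(\lambda,y)|\le C|\lambda|^{-2a}$ for all $\lambda\in\C$ and $y\in\C^r$ with $|\lambda|\ge1$ and $|y|\le\delta$.
\end{theorem}

For $y=0$ the estimate is well known, and the exponent is optimal in the limit \cite{DLY}. What we need is the
uniformity in $y$. For real phases, the analogous stability holds in two variables \cite{Kar84} and
fails in three \cite{Var76}.

We begin with an averaged form of the estimate for a single phase. The argument is the usual one based
on the functional equation.

\begin{lemma}
\label{l:average}
Let $G$ be a nonconstant polynomial on $\C^N$, let $P\in\C^N$, and let $a>0$. Assume either that $P$ is not a critical point
of $G$, or that $G(P)=0$ and $\alpha_P(G)>a$. For $\varphi\in C_c^\infty(\C^N)$, let $\rho_\varphi(\tau)$ be the mean of
\[
I_\varphi(\lambda):=\int\varphi\;\ee(\lambda G)
\]
over the circle $|\lambda|^2=e^\tau$. Then $P$ has a neighborhood $U$ such that
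\[
u_{\varphi,\eta}(T):=\int_\R\eta(\tau)\,\rho_\varphi(\tau+T)\,d\tau=O(e^{-aT})\quad\text{as $T\to+\infty$}
\]
for all $\varphi\in C_c^\infty(U)$ and $\eta\in C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
If $P$ is not critical, we take $U$ free of critical points. Then $I_\varphi(\lambda)$ is
rapidly decreasing, by integration by parts.

In the other case, write $b_{G,P}(s)=(s+1)b(s)$, and choose $U$ on which there is an equation
$(s+1)b(s)G^s=B(s)G^{s+1}$. Write
\[
B(s)=\sum_iB_i(s)\partial_i+\beta(s)
\]
where $\beta(s)$ is a polynomial in $s$ whose coefficients are functions. Setting $s=-1$ in the equation gives $\beta(-1)=0$,
hence $\beta(s)=(s+1)\beta_0(s)$. After dividing by $s+1$, we find that the operator
\[
L(s):=b(s)-\sum_iB_i(s)\circ(\partial_iG)-\beta_0(s)\,G
\]
annihilates $G^s$. In particular, $L(j)G^j=0$ for every integer $j\ge0$.

Let $\theta:=\lambda\partial_\lambda$. By expanding the exponential, we get $L(\theta)e^{\lambda G}=0$. Note that
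$(\partial_iG)e^{\lambda G}=\lambda^{-1}\partial_ie^{\lambda G}$ and
$Ge^{\lambda G}=\lambda^{-1}\theta e^{\lambda G}$. Therefore
\[
b(\theta)e^{\lambda G}=\lambda^{-1}Q(\theta)e^{\lambda G},
\quad\text{where}\quad
Q(s):=\sum_iB_i(s-1)\partial_i+s\,\beta_0(s-1).
\]
We multiply this identity by the one obtained from it by replacing $\lambda$ with $-\lambda$ and conjugating.
Holomorphic differential operators commute with antiholomorphic functions, and $b$ has real coefficients, so
\[
b(\theta)b(\bar\theta)\,\ee(\lambda G)=-|\lambda|^{-2}Q(\theta)\bar Q(\bar\theta)\,\ee(\lambda G).
\]
Integrating against $\varphi$, and then by parts, we obtain
\[
b(\theta)b(\bar\theta)I_\varphi=|\lambda|^{-2}\sum_{j,l}\theta^j\bar\theta^lI_{\varphi_{jl}}
\]
for finitely many $\varphi_{jl}\in C_c^\infty(U)$. If $\lambda=e^{\tau/2+i\sigma}$, then
$\theta=\partial_\tau-\frac i2\partial_\sigma$. Thus both $\theta$ and $\bar\theta$ become $\partial_\tau$ after
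averaging in $\sigma$, and it follows that
\begin{equation}
\label{eq:ode}
b(\partial_T)^2u_{\varphi,\eta}=e^{-T}\sum_{j,l}u_{\varphi_{jl},\eta_{jl}},
\quad\text{where}\quad
\eta_{jl}:=(-\partial_\tau)^{j+l}(e^{-\tau}\eta).
\end{equation}

Suppose that, for some $c\ge0$, we have $u_{\varphi,\eta}=O(e^{-cT})$ for all $\varphi$ and $\eta$. This holds for $c=0$, since
$I_\varphi$ is bounded. Let $c':=\min\{c+1,a\}$. The right hand side of \eqref{eq:ode} is $O(e^{-c'T})$.
The operator $b(\partial_T)^2$ is a product of factors $\partial_T+\mu$ with $\mu\ge\alpha_P(G)>c'$, and
for each such factor the estimate $(\partial_T+\mu)u=O(e^{-c'T})$ implies that $u=O(e^{-c'T})$. Hence we can replace $c$ with $c'$.
We reach $c=a$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniform}]
Let $F(x,y):=f(x)+\sum y_jg_j(x)$ and $S:=\Supp\varphi$. Fix a positive integer $k$ large enough that
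\begin{equation}
\label{eq:k}
\frac{4ka'-2r-4}{2k+2r+2}\ge2a.
\end{equation}
On $(\C^n)^{2k}\times\C^r$, consider the polynomial
\[
G(x^{(1)},\dots,x^{(2k)},y):=\sum_{i=1}^{2k}(-1)^iF(x^{(i)},y).
\]
Since $\varphi$ is real and $\overline{\ee(w)}=\ee(-w)$, we have
\[
|I(\lambda,y)|^{2k}=\int_{(\C^n)^{2k}}\ee(\lambda G)\prod_i\varphi(x^{(i)}).
\]

Let $P=(P_1,\dots,P_{2k},0)$ be a point of $S^{2k}\times\{0\}$. If $P$ is a critical point of $G$, then each $P_i$ is a
critical point of $f$. In this case $G(P)=0$ and, by restricting to $y=0$ and applying parts \eqref{i:restriction} and
\eqref{i:TS} of Theorem~\ref{t:facts}, we get
\[
\alpha_P(G)\ge\sum_{i=1}^{2k}\alpha_{P_i}(f)>2ka'.
\]
Therefore Lemma~\ref{l:average} applies, with exponent $2ka'$, at every point of $S^{2k}\times\{0\}$.
By compactness, finitely many of the resulting neighborhoods cover $S^{2k}\times\{|y|\le3\delta\}$ for some $\delta>0$.

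Choose a smooth function $\psi(y)\ge0$ that is supported in $\{|y|\le3\delta\}$ and equal to $1$ on $\{|y|\le2\delta\}$,
and a function $\eta\ge0$ in $C_c^\infty(\R)$ that is equal to $1$ on $[-2,2]$. We apply the lemma to the amplitude
$\psi(y)\prod\varphi(x^{(i)})$, using a partition of unity. Taking $e^T=R^2$, we obtain
\begin{equation}
\label{eq:moment}
\int_{R/2\le|\lambda|\le2R}\;\int_{|y|\le2\delta}|I(\lambda,y)|^{2k}\le C_1R^{2-4ka'}
\quad\text{for all $R\ge1$.}
\end{equation}

Now fix $(\lambda_0,y_0)$ with $R:=|\lambda_0|\ge1$ and $|y_0|\le\delta$, and let $M:=|I(\lambda_0,y_0)|$.
We have $M\le\int|\varphi|$, and the first derivatives of $I$ are $O(R)$ on the domain of integration in \eqref{eq:moment}.
Hence there is a constant $c>0$, independent of $(\lambda_0,y_0)$, such that the ball of radius $cM/R$ around
$(\lambda_0,y_0)$ lies in this domain and $|I|\ge M/2$ on the ball. As the ball has real dimension $2r+2$,
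\eqref{eq:moment} gives
\[
M^{2k+2r+2}\le C_2R^{2r+4-4ka'}.
\]
By \eqref{eq:k}, we conclude that $M\le CR^{-2a}$.
\end{proof}

\section{Decomposable ideals}
\label{s:decomposable}

\begin{definition}
A nonzero ideal $\fc\subset\C[x_1,\dots,x_n]$ is \emph{decomposable} at $P$ if
\[
\fc=(g_1h_1,\dots,g_rh_r)
\]
for some nonzero $g_j,h_j\in\fm_P$.
\end{definition}

\begin{example}
The product of two nonzero ideals contained in $\fm_P$ is decomposable at $P$, and so is any sum of such products.
A nonzero monomial ideal is decomposable at the origin if and only if it is contained in $\fm_0^2$.
\end{example}

We say that $f$ is \emph{integral over $\fc$ at $P$} if it belongs to the integral closure of $\fc\cO_{X,P}$. In this case
$|f|\le C\max_j|g_jh_j|$ near $P$, and $v(f)\ge v(\fc)$ for every divisorial valuation $v$ with center $P$.
Note that $f\in\fm_P^2$, so that $P$ is a critical point of $f$.

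\begin{theorem}
\label{t:discrepancy}
Let $\fc$ be decomposable at $P$, let $f\ne0$ be a polynomial that is integral over $\fc$ at $P$, and let
$\alpha:=\alpha_P(f)$.
\begin{enumerate}
\item
\label{i:disc}
If $\alpha>1$, then $A(v)\ge v(f)+(\alpha-1)\,v(\fc)$ for every divisorial valuation $v$ with center $P$.
\item
\label{i:bound}
In any case, $\alpha\le\lct_P(\fc)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $\alpha>1$. Fix $v$, and fix real numbers $1<a<a'<\alpha$. Let $N:=v(\fc)$.
Write $\fc=(g_1h_1,\dots,g_rh_r)$ as in the definition, and set $g_{r+j}:=h_j$. For $1\le j\le r$, we define
\[
w_j:=N\,\frac{v(g_j)}{v(g_jh_j)}
\qquad\text{and}\qquad
w_{r+j}:=N\,\frac{v(h_j)}{v(g_jh_j)}.
\]
Then $w_j+w_{r+j}=N$. As all the factors vanish at the center of $v$, we have
\[
0<w_j<N\quad\text{and}\quad w_j\le v(g_j)\qquad\text{for $1\le j\le2r$.}
\]
Let $\gamma$ and $\gamma'$ be any numbers such that $\max_j(w_j/N)<\gamma<\gamma'<1$.

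We start by constructing a cutoff function. Let $\kappa_0$ be a smooth, even, compactly supported probability density
on $\C$, let $\kappa:=\kappa_0*\kappa_0$, and set
\[
\chi(z):=\int_\C\kappa(\xi)\,\ee(\xi z)\,d\xi.
\]
This is the square of a real Schwartz function, and $0\le\chi\le\chi(0)=1$.
Let $\varphi\ge0$ be a smooth function equal to $1$ near $P$. We take its support small enough that
$|f|\le C\max|g_jh_j|$ on it and that the hypothesis of Theorem~\ref{t:uniform} holds (see Remark~\ref{r:nearby}).
For small $t>0$, we define
\[
W_t:=\varphi\prod_{j=1}^{2r}\chi(t^{-\gamma'w_j}g_j)
\qquad\text{and}\qquad
\widehat W_t(\lambda):=\int_{\C^n}W_t\;\ee(\lambda f).
\]
Let $R:=t^{-\gamma N}$. We claim that
\begin{equation}
\label{eq:claim}
|\widehat W_t(\lambda)|\le C\max\{|\lambda|,R\}^{-2a}\quad\text{for all $\lambda\in\C$ and all small $t$.}
\end{equation}
Here and below, constants are independent of $t$ and $\lambda$.

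Suppose first that $|\lambda|\ge R$. By the definition of $\chi$, the number $\widehat W_t(\lambda)$ is the average of the integrals
$I(\lambda,y)$ of Theorem~\ref{t:uniform}, taken at
\[
y_j=\xi_j\,t^{-\gamma'w_j}/\lambda\qquad(1\le j\le2r),
\]
with respect to the probability measure $\prod\kappa(\xi_j)\,d\xi_j$. We have
$|y_j|\le Ct^{\gamma N-\gamma'w_j}$, and this tends to zero with $t$. Thus \eqref{eq:claim} follows in this range from
Theorem~\ref{t:uniform}.

For $|\lambda|\le R$, it suffices to bound $\widehat W_t(0)=\int W_t$, because $W_t\ge0$. Choose $\epsilon>0$ such that
$2\epsilon<(\gamma'-\gamma)N$, and let
\[
S_t:=\{x\in\Supp\varphi\mid|g_j(x)|\le t^{\gamma'w_j-\epsilon}\text{ for $1\le j\le2r$}\}.
\]
Since $\chi$ is rapidly decreasing, the integral of $W_t$ over the complement of $S_t$ is $O(t^\ell)$ for every $\ell$.
On $S_t$ we have $|g_jh_j|\le t^{\gamma'N-2\epsilon}$ for $1\le j\le r$, hence
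\[
|Rf|\le Ct^{(\gamma'-\gamma)N-2\epsilon}.
\]
It follows that $\re\ee(Rf)\ge1/2$ on $S_t$ for small $t$. Using the case already treated, we get
\[
\int W_t\le2\re\widehat W_t(R)+3\int_{\C^n\setminus S_t}W_t\le CR^{-2a}.
\]
This proves \eqref{eq:claim}.

As $a>1$, the claim implies that $\int_\C|\widehat W_t(\lambda)|\,d\lambda\le CR^{2-2a}$.
Setting $\Lambda:=t^{-\gamma v(f)}$, we deduce that
\begin{equation}
\label{eq:upper}
\int_{\C^n}W_t\,\chi(\Lambda f)
=\Lambda^{-2}\int_\C\kappa(\lambda/\Lambda)\,\widehat W_t(\lambda)\,d\lambda
\le C\,t^{2\gamma(v(f)+(a-1)N)}.
\end{equation}
The integrand on the left is nonnegative. On the set $\Omega_t$ of Lemma~\ref{l:tube}, the functions $\Lambda f$ and
$t^{-\gamma'w_j}g_j$ tend uniformly to zero, so the integrand is at least $1/2$ there for small $t$.
The left hand side of \eqref{eq:upper} is therefore bounded below by a positive multiple of $t^{2A(v)}$. Letting $t\to0$, we obtain
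\[
A(v)\ge\gamma\big(v(f)+(a-1)N\big).
\]
We now let $\gamma\to1$ and $a\to\alpha$. This proves \eqref{i:disc}.

For \eqref{i:bound}, by \eqref{eq:lct} it suffices to check that $A(v)\ge\alpha\,v(\fc)$ for every divisorial valuation $v$
with center $P$. Since $v(f)\ge v(\fc)$, this follows from \eqref{i:disc} if $\alpha>1$, and from
Theorem~\ref{t:facts}\eqref{i:lct} if $\alpha\le1$.
\end{proof}

\begin{example}
\label{e:cone}
Let $f$ be homogeneous of degree $d$, where $2\le d<n$, with an isolated singularity at the origin, so that $\alpha_0(f)=n/d$.
Taking $\fc=\fm_0^d$, we have equality in \eqref{i:bound}. We also have equality in \eqref{i:disc} for the order of
vanishing at the origin.
\end{example}

The Jacobian ideal provides a decomposable ideal at every singular point.

\begin{corollary}
\label{c:jacobian}
Let $P$ be a critical point of a nonconstant polynomial $f$ with $f(P)=0$. Then $\alpha_P(f)\le\lct_P(\fm_PJ_f)$.
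If $\alpha_P(f)>1$, then
\[
\lct_P\big((f)+J_f^2\big)\ge\frac{\alpha_P(f)+1}2.
\]
\end{corollary}

\begin{proof}
The ideal $\fc:=\fm_PJ_f$ is decomposable at $P$, because $J_f\subset\fm_P$. Moreover, $f$ is integral over $\fc$ at $P$.
This is classical: for every formal arc $x(t)$ through $P$, the chain rule gives
$\ord_tf(x(t))\ge\ord_t\fc(x(t))$, and one concludes by the valuative criterion (see \cite[Section~7.1]{HS06}).
The first assertion is then Theorem~\ref{t:discrepancy}\eqref{i:bound}.

Let $v$ be a divisorial valuation with center $P$, and let $d:=v((f)+J_f^2)$. Then $v(f)\ge d$ and $v(\fc)\ge v(J_f)\ge d/2$.
If $\alpha_P(f)>1$, Theorem~\ref{t:discrepancy}\eqref{i:disc} gives $A(v)\ge d+(\alpha_P(f)-1)d/2$, and we conclude by \eqref{eq:lct}.
\end{proof}

\begin{remark}
Let $\ell:=\lct_P((f)+J_f^2)$. Together with the inequality of \cite{CM}, the corollary shows that
\[
\ell-1\le\alpha_P(f)-1\le2(\ell-1)
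\]
at every singular point $P$ with $\alpha_P(f)>1$. By \cite{Mus02}, the number $\ell$ is determined by the dimensions of the
jet schemes of the subscheme defined by $(f)+J_f^2$ near $P$. These dimensions therefore determine $\alpha_P(f)-1$
up to a factor of two.
\end{remark}

\section{Poles of zeta functions}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO$, maximal ideal $\fp=(\varpi)$, and residue field of
cardinality $q$. For $z\in K^\times$, we write $|z|=q^{-\ord z}$ and $\ac z=z\varpi^{-\ord z}$. The Haar measure on $K^n$ is normalized
so that $\cO^n$ has volume one. We fix a nonconstant $f\in K[x_1,\dots,x_n]$ and a locally constant function
$\Phi\colon K^n\to\C$ with compact support. For a character $\omega$ of $\cO^\times$, we set
\[
Z_\Phi^*(s,\omega):=
\begin{cases}
(1-q^{-1-s})\,Z_\Phi(s,\omega)&\text{if $\omega$ is trivial,}\\
Z_\Phi(s,\omega)&\text{otherwise.}
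\end{cases}
\]
The \emph{nontrivial poles} of $Z_\Phi(s,\omega)$ are the poles of $Z_\Phi^*(s,\omega)$.

\begin{definition}
A measurable function $u\colon K\to\C$ is \emph{balanced of level $m$} if $|u|\le1$, $u$ vanishes outside $\fp^m$,
and $\int_Ku=0$. We say that $(f,\Phi)$ \emph{decays at rate $c$} if there is a constant $C$ such that
\[
\Big|\int_{K^n}\Phi\cdot(u\circ f)\Big|\le Cq^{-cm}
\]
for all $m\ge0$ and all balanced functions $u$ of level $m$.
\end{definition}

Note that a balanced function of level $m$ has integral zero over every coset of $\fp^l$ with $l\le m$.
Indeed, such a coset either contains $\fp^m$ or is disjoint from it.

\begin{lemma}
\label{l:decay}
If $(f,\Phi)$ decays at rate $c$, then $Z_\Phi^*(s,\omega)$ has no poles with $\re(s)>-c$, for any $\omega$.
\end{lemma}

\begin{proof}
Expand $Z_\Phi^*(s,\omega)$ as a Laurent series in $q^{-s}$. The coefficient of $q^{-ms}$ is $\int\Phi\cdot(u_m\circ f)$, where
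\[
u_m=
\begin{cases}
\mathbf 1_{\{\ord=m\}}-q^{-1}\mathbf 1_{\{\ord=m-1\}}&\text{if $\omega$ is trivial,}\\
\mathbf 1_{\{\ord=m\}}\cdot(\omega\circ\ac)&\text{otherwise.}
\end{cases}
\]
In both cases $u_m$ is balanced of level $m-1$. The series therefore converges for $\re(s)>-c$.
\end{proof}

The next two lemmas are standard (cf.\ \cite{Igu00,CMN19}); we include the proofs in the form we need.
Given generators $a_1,\dots,a_k$ of an ideal $\fa\subset K[x_1,\dots,x_n]$, we write $|\fa(x)|:=\max|a_i(x)|$.
On a compact set, this function is independent of the generators up to a bounded factor.

\begin{lemma}
\label{l:volume}
Let $\fa$ be a nonzero ideal, let $S\subset K^n$ be compact and open, and let $c>0$ be such that $c<\lct_P(\fa)$ for all $P\in S$. Then
\[
\vol\{x\in S\mid|\fa(x)|\le\epsilon\}=O(\epsilon^c).
\]
\end{lemma}

\begin{proof}
It suffices to show that $|\fa|^{-c}$ is integrable on $S$. Let $\pi\colon Y\to\A_K^n$ be a log resolution of $\fa$.
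The inverse image of $S$ in $Y(K)$ is compact. Near each of its points, there are analytic coordinates $y_i$ in which
$|\fa\circ\pi|$ and the absolute value of the Jacobian determinant are constant multiples of $\prod|y_i|^{N_i}$ and
$\prod|y_i|^{k_i}$, respectively. The hypothesis on $c$ gives $k_i-cN_i>-1$ for all $i$, and the assertion follows by change of variables.
\end{proof}

\begin{lemma}
\label{l:stationary}
If $0<c<\lct_P((f)+J_f^2)$ for all $P\in\Supp\Phi$, then $(f,\Phi)$ decays at rate $c$.
\end{lemma}

\begin{proof}
The function $\Phi$ is a linear combination of indicator functions of balls contained in its support.
After an affine change of coordinates, we may thus assume that $\Phi=\mathbf 1_{\cO^n}$. Multiplying $f$ by a power of $\varpi$ only shifts
the levels by a constant, so we may also assume that $f$ has coefficients in $\cO$.

Let $u$ be balanced of level $m$, and let $x\in\cO^n$ be a point at which $e:=\min_i\ord\partial_if(x)$ satisfies $2e+1\le m$.
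The value of $e$ is the same at all points of the ball $x+\varpi^{e+1}\cO^n$, and
\[
f(x+\varpi^{e+1}y)=f(x)+\varpi^{2e+1}\big(\ell(y)+\varpi\,r(y)\big),
\]
where $\ell$ is a linear form over $\cO$ that is nonzero modulo $\fp$, and $r\in\cO[y]$. By Hensel's lemma, the map $\ell+\varpi r$
sends the Haar measure of $\cO^n$ to that of $\cO$. Hence the integral of $u\circ f$ over the ball is proportional to
the integral of $u$ over $f(x)+\fp^{2e+1}$, which is zero.

These balls partition the set where $2e+1\le m$. At the remaining points, $u\circ f$ vanishes unless
$\ord f(x)\ge m$ and $2\ord\partial_if(x)\ge m$ for all $i$. We conclude by Lemma~\ref{l:volume}.
\end{proof}

\begin{theorem}
\label{t:poles}
Let $\alpha>1$ be a real number such that $\alpha_P(f)\ge\alpha$ for every $P\in\Supp\Phi$ with $f(P)=0$.
Then $(f,\Phi)$ decays at every rate $c<(\alpha+1)/2$. In particular, for every $\omega$, all nontrivial poles of
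$Z_\Phi(s,\omega)$ have real part at most $-(\alpha+1)/2$.
\end{theorem}

\begin{proof}
Let $P\in\Supp\Phi$. If $f(P)\ne0$, or if $P$ is not a critical point, then $\lct_P((f)+J_f^2)=\infty$.
Otherwise, this threshold is at least $(\alpha+1)/2$ by Corollary~\ref{c:jacobian}. The theorem now follows from
Lemmas~\ref{l:stationary} and~\ref{l:decay}.
\end{proof}

\begin{corollary}
\label{c:count}
Assume that $f$ has coefficients in $\cO$, and let $\alpha>1$ be a real number such that $\alpha_P(f)\ge\alpha$ at every zero
$P\in\cO^n$ of $f$. Let $N_m$ be the number of zeros of $f$ in $(\cO/\fp^m)^n$. Then there is a constant $\sigma\ge0$ such that
\[
q^{-m(n-1)}N_m=\sigma+O(q^{-cm})\quad\text{for every $c<(\alpha-1)/2$.}
\]
\end{corollary}

\begin{proof}
We may assume that $c>0$. Let $d_m:=q^{-m(n-1)}N_m=q^m\vol\{x\in\cO^n\mid f(x)\in\fp^m\}$. Then
\[
d_{m+1}-d_m=q^{m+1}\int_{\cO^n}u\circ f,
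\]
where $u=\mathbf 1_{\fp^{m+1}}-q^{-1}\mathbf 1_{\fp^m}$ is balanced of level $m$. By Theorem~\ref{t:poles}, applied with rate $c+1$,
this difference is $O(q^{-cm})$. The assertion follows by summing over $m$.
\end{proof}

\begin{remark}
The bound $-(\alpha+1)/2$ cannot be improved to \eqref{eq:conj} by sharpening Corollary~\ref{c:jacobian}.
In Example~\ref{e:cone}, the integral closure of $J_f$ is $\fm_0^{d-1}$, and blowing up the origin gives
\[
\lct_0\big((f)+J_f^2\big)=\frac{n+d-2}{2d-2}=1+\frac d{2d-2}\,\big(\alpha_0(f)-1\big).
\]
If $d\to\infty$ with $n/d$ fixed, this tends to $(\alpha_0(f)+1)/2$. The loss is in
Lemma~\ref{l:stationary}, which only uses first order cancellation.
\end{remark}

\section{General sums of products}

We now consider polynomials for which the cancellation can be seen directly on a resolution. We keep the notation of the previous section.

\begin{definition}
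Let $\fc\subset K[x_1,\dots,x_n]$ be an ideal, let $f\in\fc$ be nonconstant, and let $P\in K^n$. We say that $f$ is
\emph{transverse to $\fc$ at $P$} if there is a log resolution $\pi\colon Y\to X=\A_K^n$ of $\fc$ with the following property.
Writing
\[
\fc\cO_Y=\cO_Y(-F)\qquad\text{and}\qquad\dv(f\circ\pi)=F+D,
\]
in a neighborhood of $\pi^{-1}(P)$ the divisor $D$ is smooth (possibly empty), it has no common components with $F+K_{Y/X}$,
and $D+F+K_{Y/X}$ has simple normal crossing support.
\end{definition}

For monomial ideals and toric resolutions, this is a form of nondegeneracy with respect to the Newton polyhedron.
The next proposition extends the cancellation that is familiar from that case.

\begin{proposition}
\label{p:transverse}
If $f$ is transverse to $\fc$ at $P$, then for $\Phi$ supported near $P$ the pair $(f,\Phi)$ decays at every rate $c<\lct_P(\fc)$.
\end{proposition}

\begin{proof}
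We may assume that $c>0$. As $\pi$ is proper, there is a Zariski neighborhood of $P$ over which the conditions on $D$ hold
and on which $\lct_{P'}(\fc)\ge\lct_P(\fc)$ for all $P'$. We assume that $\Phi$ is supported in this neighborhood.

Let $u$ be balanced of level $m$. We pull back the integral of $\Phi\cdot(u\circ f)$ to $Y(K)$. The inverse image of $\Supp\Phi$ is compact,
and we can partition it into finitely many pieces, independently of $u$ and $m$, with the following properties.
Each piece is a coset of $(\fp^l)^n$ in some analytic coordinates $y_1,\dots,y_n$. On the piece, $\Phi\circ\pi$ is constant,
$F$ is defined by a monomial $M$ in the coordinates, and the Jacobian determinant of $\pi$ has the absolute value of a constant
times a monomial $M'$. Finally, one of the following holds:
\begin{enumerate}
\item[(a)]
$|f\circ\pi|$ is a positive constant multiple of $|M|$;
\item[(b)]
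$f\circ\pi=My_n$, and neither $M$ nor $M'$ involves $y_n$.
\end{enumerate}
Here (b) is obtained near a point of $D$ by taking $(f\circ\pi)/M$ as the last coordinate.

In case (a), the integrand vanishes unless $|M|\le Cq^{-m}$. In case (b), we first integrate with respect to $y_n$.
As $y_n$ varies, $My_n$ runs uniformly over a coset of $M\fp^l$, so this integral vanishes if $\ord M+l\le m$.
Thus in both cases only the points with $|M|\le Cq^{-m}$ contribute. Since $|\fc\circ\pi|$ is bounded by a constant multiple of $|M|$, we obtain
\[
\Big|\int\Phi\cdot(u\circ f)\Big|\le C'\vol\{x\in\Supp\Phi\mid|\fc(x)|\le C'q^{-m}\}.
\]
We conclude by Lemma~\ref{l:volume}.
\end{proof}

In general, the rate given by the proposition can be much smaller than the minimal exponent: think of
$\fc=(f)+\fm_P^k$ for large $k$. For decomposable ideals, this is ruled out by Theorem~\ref{t:discrepancy}.

\begin{theorem}
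\label{t:general}
Let $g_j,h_j\in K[x_1,\dots,x_n]$, for $1\le j\le r$, be nonzero polynomials vanishing at $P\in K^n$, and let
$\fc=(g_1h_1,\dots,g_rh_r)$.
\begin{enumerate}
\item
\label{i:transverse}
If $f\in\fc$ is transverse to $\fc$ at $P$, then for $\Phi$ supported near $P$ and for every $\omega$, all nontrivial poles of
$Z_\Phi(s,\omega)$ have real part at most $-\alpha_P(f)$.
\item
\label{i:generic}
For $(c_1,\dots,c_r)$ in a nonempty Zariski open subset of $K^r$, the polynomial $f=\sum c_jg_jh_j$ is transverse to $\fc$ at $P$
and $\alpha_P(f)=\lct_P(\fc)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{p:transverse} and Lemma~\ref{l:decay}, the nontrivial poles in \eqref{i:transverse} have real part at most $-\lct_P(\fc)$.
By Theorem~\ref{t:discrepancy}\eqref{i:bound}, we have $\alpha_P(f)\le\lct_P(\fc)$. This proves \eqref{i:transverse}.

On any log resolution of $\fc$, the pullbacks of the products $g_jh_j$ generate $\cO_Y(-F)$. A general linear combination
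is therefore transverse to $\fc$, by Bertini's theorem. It remains to check that $\alpha_P(f)\ge\lct_P(\fc)$, and this inequality is known for
a general linear combination of generators of any ideal. Indeed, when $\alpha_P(f)$ is finite, its negative is a root of the
Bernstein--Sato polynomial of $\fc$ at $P$ \cite{MP20b}, and the largest root of that polynomial is $-\lct_P(\fc)$ \cite{BMS06}.
\end{proof}

\begin{example}
Let $g_1,\dots,g_k$ be nonzero polynomials vanishing at $P$, let $\fa$ be the ideal they generate, and let $G$ be a general form of degree
$d\ge2$ in $k$ variables. The theorem applies to $f=G(g_1,\dots,g_k)$ with $\fc=\fa^d$. It gives
\[
\alpha_P(f)=\frac{\lct_P(\fa)}d,
\]
and \eqref{eq:conj} holds for $f$ near $P$, whatever the singularities of the scheme defined by $\fa$.
The formula fails for $d=1$, as one sees by taking $\fa=\fm_P$.
\end{example}

\end{document}
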